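\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Dir}{\operatorname{Dir}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
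\newcommand{\cD}{\mathcal{D}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Limit distributions of analytic manifolds in homogeneous spaces and improvability of Dirichlet's theorem for matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the limits of translates of an arbitrary analytic manifold, by an arbitrary sequence, in a finite volume quotient $G/\Gamma$ of a connected Lie group. Along a subsequence, the translates either diverge or converge, both as measures and as sets, to an analytic family of translates of one closed orbit. We deduce that on every analytic manifold of $m$ by $n$ matrices the Dirichlet constant agrees almost everywhere with a continuous function. Thus Dirichlet's theorem is non-improvable almost everywhere if and only if it is non-improvable on a dense set. We prove a zero-one law for improvability on curves not contained in a constraining pencil, and we show that this law fails for a line in $\R^3$. We also extend the equidistribution theorem of Shah and L.~Yang to smooth maps and arbitrary weights.
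\end{abstract}

\maketitle

\section{Introduction}

\subsection{Diophantine approximation for matrices}
Let $\Phi\in\M(m\times n,\R)$ and $N\ge1$. Dirichlet's theorem says that, for $\mu=1$ and the supremum norm, the system
\[
\norm{p}\le \mu N^m,\qquad \norm{\Phi p-q}\le \mu N^{-n}
\]
has a solution $p\in\Z^n\setminus\{0\}$, $q\in\Z^m$. The matrix $\Phi$ is \emph{$DT$-improvable} if, for some $\mu<1$, the system is solvable for all large $N$.

Davenport and Schmidt \cite{DS} began the metric study of this property, and Kleinbock and Weiss \cite{KW} treated it by homogeneous dynamics. For $m=1$, Shah \cite{S09} showed that almost no point of an analytic curve is $DT$-improvable, provided that the curve lies in no proper affine subspace. Shah and L.~Yang \cite{SLY} obtained the same conclusion for all $(m,n)$ and for the curves which they call \emph{supergeneric}. P.~Yang \cite{PY} extended it to the analytic curves which lie in no weakly constraining pencil (see \cite{ABRS}) and in no proper partial flag subvariety. Under the same hypothesis, Solan and Wieser \cite{SW} proved Birkhoff genericity. For degenerate manifolds of vectors, sufficient arithmetic conditions are given in \cite{KSSY,SPY24,SPY26}.

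Our first aim is to treat all analytic manifolds of matrices, with no non-degeneracy or arithmetic assumption. We also allow weights. Put $H=\SL(m+n,\R)$ and
\[
a(t)=\operatorname{diag}(e^{r_1t},\dots,e^{r_mt},e^{-r'_1t},\dots,e^{-r'_nt}),\qquad
u(\Phi)=\begin{bmatrix}\mathrm I_m&\Phi\\ &\mathrm I_n\end{bmatrix},
\]
where $r_i,r'_j>0$ and $\sum r_i=\sum r'_j$. The \emph{standard weights} are $r_i=n$, $r'_j=m$. For a unimodular lattice $\Lambda$, let $\delta(\Lambda)\le1$ be the least supremum norm of a nonzero vector of $\Lambda$. The \emph{Dirichlet constant} of $\Phi$ is
\[
\Dir(\Phi)=\limsup_{t\to\infty}\delta\big(a(t)u(\Phi)\Z^{m+n}\big).
\]
For the standard weights, $\Phi$ is $DT$-improvable exactly when $\Dir(\Phi)<1$. For other weights we take this as the definition. Throughout the paper, $U$ is a connected open subset of $\R^d$.

\begin{theorem}\label{thm:dir}
Let $\varphi:U\to\M(m\times n,\R)$ be any analytic map. Then the function
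\[
\Dir_\varphi(s):=\limsup_{t\to\infty,\ s'\to s}\delta\big(a(t)u(\varphi(s'))\Z^{m+n}\big)
\]
is continuous. One has $\Dir(\varphi(s))\le\Dir_\varphi(s)$ for all $s$, with equality for almost all $s$. In particular, the set of $s$ for which $\varphi(s)$ is not $DT$-improvable has full measure if and only if it is dense in $U$.
\end{theorem}

Kleinbock \cite{K} proved that if one point of a connected analytic manifold is not singular, then almost no point is singular. It is natural to expect a zero-one law for $DT$-improvability too. To state what is true we need a definition. For a finite dimensional representation $V$ of $H$, write $V=V^+\oplus V^0\oplus V^-$ and $v=v^++v^0+v^-$ for the decomposition into vectors expanded, fixed and contracted by $a(t)$, $t>0$.

\begin{definition}\label{def:stable}
An analytic map $\varphi:U\to\M(m\times n,\R)$ is \emph{stable} if there are no $V$ and $v\in V\setminus\{0\}$ with $u(\varphi(s))v\in V^-$ for all $s\in U$.

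A $C^\infty$ map $\varphi$ is \emph{expanding at $s_0$} if, for every nontrivial irreducible $V$ and every $v\in V\setminus\{0\}$, the function $s\mapsto(u(\varphi(s))v)^+$ does not vanish to infinite order at $s_0$.
\end{definition}

\begin{remark}\label{rem:stable}
Take the standard weights. The \emph{generic} curves of \cite{SLY} are stable, by the Basic Lemma of \cite[\S2]{SLY}. More generally, so is every analytic curve which lies in no constraining pencil \cite[Theorem 1.2 and \S6]{PY}. Supergeneric curves are expanding at every point \cite[Lemma 4.3]{SLY}.
\end{remark}

\begin{theorem}\label{thm:01}
\begin{enumerate}
\item If $\varphi$ is analytic and stable, then either almost every point of $\varphi$ is $DT$-improvable or almost no point is.
\item For $m=1$, $n=3$ and the standard weights, there is a line $\varphi(s)=b+sc$ such that $\Dir(\varphi(s))\le1/2$ for all $|s|\le1/400$, while $\Dir(\varphi(s))=1$ for almost all $|s|\ge1$.
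\end{enumerate}
\end{theorem}

For $m=1$, $n=2$ and the standard weights, the zero-one law holds on every connected analytic curve by \cite{S09,KSSY}. So the example in (2) has the least possible $n$.

\subsection{Limit distributions of translates on homogeneous spaces}
Let $G$ be a connected Lie group with Lie algebra $\g$, let $\Gamma$ be a lattice in $G$, and put $X=G/\Gamma$. Let $\cL$ be the class of closed connected subgroups $F$ for which $F\cap\Gamma$ is a lattice in $F$. For $F\in\cL$ the orbit $F\Gamma/\Gamma$ is closed; its invariant probability measure is denoted by $\mu_F$. Let $\cH$ consist of those $F\in\cL$ for which $\Ad(F\cap\Gamma)$ is Zariski dense in $\Ad F$.

Margulis \cite{Ma} asked for the distribution of the translates $gY$ of a submanifold $Y\subset X$ as $g\to\infty$. Our main theorem answers this qualitatively for all analytic $Y$. Given an analytic map $\phi:U\to G$ and arbitrary $g_i,h_i\in G$, put
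\begin{equation}\label{eq:seq}
\phi_i(s)=g_i\,\phi(s)\,h_i .
\end{equation}
We say that $\{\phi_i\}$ \emph{diverges} if $\phi_i(s)\Gamma\to\infty$ uniformly on compact subsets of $U$. We say that it is \emph{equidistributed} if $\frac1{|B|}\int_Bf(\phi_i(s)\Gamma)\dd s\to\int f\dd\mu_G$ for every ball $B\subset U$ and every $f\in C_c(X)$.

\begin{theorem}\label{thm:main}
After passing to a subsequence, either $\{\phi_i\}$ diverges, or there are a group $F\in\cH$, an open set $U'\subset U$ of full measure, and probability measures $\nu_s$ on $X$, for $s\in U'$, with the following properties.
\begin{enumerate}
\item Near each point of $U'$ one has $\nu_s=\xi(s)\mu_F$, where $\xi$ is an analytic map into $G$.
\item For every ball $B\subset U$ and every $f\in C_c(X)$,
\[
\lim_{i\to\infty}\int_Bf(\phi_i(s)\Gamma)\dd s=\int_B\int_X f\dd\nu_s\dd s .
\]
\item The graphs of $s\mapsto\phi_i(s)\Gamma$ converge to $Z=\{(s,y):s\in U',\ y\in\supp\nu_s\}$. That is, each point of $Z$ is the limit of a sequence $(s_i,\phi_i(s_i)\Gamma)$, and all accumulation points in $U\times X$ of such sequences lie in $Z$.
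\end{enumerate}
\end{theorem}

Part (3) controls every parameter and not only most parameters; this is what gives Theorem \ref{thm:dir}. We also obtain a necessary and sufficient condition for equidistribution. Let $D_j\phi=(\partial_j\phi)\phi^{-1}:U\to\g$ be the logarithmic derivative. Let $G$ act on $\bigwedge\g$ through $\Ad$. For a subgroup $F$ with Lie algebra $\f$, fix a nonzero $p_F\in\bigwedge^{\dim F}\f$.

\begin{corollary}\label{cor:crit}
Fix a ball $B\subset U$. The sequence $\{\phi_i\}$ is equidistributed if and only if no subsequence diverges and there is no proper subgroup $F\in\cH$ such that, along some subsequence and for some $\gamma_i\in\Gamma$,
\begin{equation}\label{eq:star}
\sup_i\,\sup_{s\in B}\Big(\norm{\phi_i(s)\gamma_ip_F}+\sum_j\norm{D_j\phi_i(s)\wedge\phi_i(s)\gamma_ip_F}\Big)<\infty .
\end{equation}
\end{corollary}

We prove these two statements for a larger class of sequences, which includes polynomial maps of bounded degree. This lets us remove analyticity from the equidistribution theorem of \cite{SLY}.

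\begin{theorem}\label{thm:smooth}
Suppose that $G$ contains $H$ and that $Hx$ is dense in $X$. Let $\varphi:U\to\M(m\times n,\R)$ be $C^\infty$ and expanding at almost every point. Then for all balls $B\subset U$ and all $f\in C_c(X)$,
\[
\lim_{t\to\infty}\frac1{|B|}\int_Bf\big(a(t)u(\varphi(s))x\big)\dd s=\int f\dd\mu_G .
\]
In particular, almost no point of such a map is $DT$-improvable.
\end{theorem}

\subsection{Relation to earlier work}
The closest results to Theorem \ref{thm:main} are those of P.~Yang \cite{PY} and of Shah and P.~Yang \cite{SPY24}. The former treats one-parameter diagonal groups and curves outside the unstable Schubert varieties. The latter characterizes equidistribution for all analytic manifolds when $m=1$ and the weights are standard. Arbitrary translating sequences were studied for pieces of orbits of subgroups in \cite{EMS,RZ,Z}, and polynomial trajectories in \cite{S94}. Theorem \ref{thm:smooth} was known for non-degenerate maps when $m=1$ \cite{SPYa,SPYb}. In that case the arithmetic conditions of \cite{SPY24} are more explicit than ours, and \cite{SPYa,SPYb} assume only finite differentiability. We prove neither rates of convergence nor Birkhoff genericity.

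Several of our tools are standard. We use Ratner's theorem \cite{R}, the linearization technique \cite{DM,MS} and quantitative non-divergence \cite{KM}. Unipotent invariance along the tangent of a curve, and Taylor approximation on shrinking balls, come from Shah's papers \cite{S09,S09b}. The choice of a smallest subgroup follows \cite{EMS}. The Noetherian argument in \S\ref{sec:basic} goes back to Bautin; see \cite{FY}. The new step is an induction on $\dim G$. When linearization produces an obstruction, we factor a convergent sequence of maps out of $\phi_i$ and continue in a subgroup, or we pass to a quotient. The \emph{tame} sequences introduced below form a class which is preserved by both operations.

\subsection{Organization of the paper}
In \S\ref{sec:2} we define tame sequences and prove unipotent invariance and non-divergence. In \S\ref{sec:3} we apply Ratner's theorem and linearization. The lemmas on analytic families are proved in \S\ref{sec:4}. Theorem \ref{thm:main}, Corollary \ref{cor:crit} and Theorem \ref{thm:smooth} are proved in \S\ref{sec:5}, and Theorems \ref{thm:dir} and \ref{thm:01} in \S\ref{sec:6}.

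\begin{notation}
Balls are closed Euclidean balls of positive radius, and $|\cdot|$ or $\Leb$ is Lebesgue measure. We write $A\ll B$ if $A\le cB$ for a constant $c$. Because of the induction, in \S\S\ref{sec:2}--\ref{sec:5} the group $\Gamma$ is only assumed to be discrete, unless it is said to be a lattice. The classes $\cL$ and $\cH$ are defined as above.
\end{notation}

\section{Non-divergence and unipotent invariance}\label{sec:2}

\subsection{Preliminaries on tame families}
\begin{definition}\label{def:tame}
A family $\cE$ of analytic maps from $U$ to a finite dimensional real vector space $V$ is \emph{tame} if each point of $U$ has a neighbourhood $U_0$ on which every $f\in\cE$ has the form
\[
f=M\,\Theta(\cdot,\lambda),\qquad M\ge0,\quad \lambda\in P_0 .
\]
Here $P$ is a finite disjoint union of open subsets of Euclidean spaces, $P_0\subset P$ is compact, $\Theta:U_0\times P\to V$ is analytic, and these data do not depend on $f$.
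\end{definition}

A finite dimensional space of analytic maps is tame. Derivatives, restrictions to lines, bilinear products and sums of members of tame families again form tame families. For sums, write $M\Theta+M'\Theta'=\max(M,M')(c\Theta+c'\Theta')$ and regard $c,c'\in[0,1]$ as parameters.

A continuous function $f\ge0$ is \emph{$(C,\alpha)$-good} on a set if $|\{s\in B:f(s)<\epsilon\sup_Bf\}|\le C\epsilon^\alpha|B|$ for all balls $B$ in that set and all $\epsilon>0$. Multiples and maxima of $(C,\alpha)$-good functions are $(C,\alpha)$-good.

\begin{lemma}[Basic Lemma]\label{lem:basic}
Let $\cE$ be a tame family on $U$.
\begin{enumerate}
\item Given a compact $K\subset U$, $r>0$ and $k\ge0$, we have $\norm{f}_{C^k(K)}\ll\sup_B\norm f$, uniformly over $f\in\cE$ and balls $B\subset K$ of radius at least $r$.
\item If $\cE$ is uniformly bounded on some ball, then one can take $M=1$ in Definition \ref{def:tame}. Moreover, each sequence in $\cE$ has a subsequence which converges, with all derivatives and locally uniformly on $U$, to an analytic map. We then call $\cE$ \emph{bounded}.
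\item Each point of $U$ has a neighbourhood on which the functions $\norm f$, $f\in\cE$, are $(C,\alpha)$-good with common constants.
\item If $f_i\in\cE$, $s_0\in U$, $r_i\to0$, and $f_i(s_0+r_i\tau)$ converges locally uniformly in $\tau\in\R^d$, then the limit is a polynomial.
\end{enumerate}
\end{lemma}

The proof is given in \S\ref{sec:basic}.

\begin{definition}
A sequence of analytic maps $\phi_i:U\to G$ is \emph{tame} if the families $\{\Ad\phi_i\}$ and $\{D_j\phi_i\}$, $1\le j\le d$, are tame.
\end{definition}

Constant maps with arbitrary values form a tame sequence. So do maps $\Xi(\cdot,\lambda_i)$, where $\Xi$ is analytic and $\lambda_i$ stays in a compact set. Since $D_j(\phi\psi)=D_j\phi+\Ad(\phi)D_j\psi$, products of tame sequences are tame. In particular \eqref{eq:seq} is tame. Tameness passes to quotients of $G$, and to closed subgroups which contain the images of the maps. If $\{\phi_i\}$ is tame and the matrix coefficients of a representation $V$ are polynomials in those of $\Ad$, then the maps $s\mapsto\phi_i(s)v$, for all $i$ and all $v\in V$, form a tame family.

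Let $\nu^i$ be the image of Lebesgue measure under $s\mapsto(s,\phi_i(s)\Gamma)\in U\times X$. We call $\{\phi_i\}$ \emph{tight} if, for every compact $K\subset U$ and every $\epsilon>0$, there is a compact $\mathcal K\subset X$ with $|\{s\in K:\phi_i(s)\Gamma\notin\mathcal K\}|<\epsilon$ for all $i$. In that case every weak-$*$ limit of $\nu^i$ has the form $\nu=\int\delta_s\otimes\nu_s\dd s$, where the $\nu_s$ are probability measures.

\begin{lemma}\label{lem:cover}
Let $B$ be a ball of radius $r$, let $\{f_v\}$ be a family of $(C,\alpha)$-good functions on $2B$, and let $0<\eta<1$. Let $E\subset B$ be measurable. Suppose that for each $s\in E$ there is exactly one index $v$ with $f_v(s)\le1$, and that $f_v(s)<\eta$ for this index. Then either some $f_v$ is at most $1$ on a ball of radius $r$ in $2B$, or $|E|\le c_dC\eta^\alpha|B|$, where $c_d$ depends only on $d$.
\end{lemma}
\begin{proof}
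Assume that the first alternative fails. For $s\in E$ with index $v$, let $B_s$ be the largest ball centred at $s$ on which $f_v\le1$. Its radius is less than $r$, and $\sup_{B_s}f_v=1$. By uniqueness, $f_v<\eta$ on $E\cap B_s$. Hence $|E\cap B_s|\le C\eta^\alpha|B_s|$. Now apply the Besicovitch covering theorem.
\end{proof}

\subsection{Unipotent invariance}
\begin{proposition}\label{prop:inv}
Let $\{\phi_i\}$ be tame and tight, with $\nu^i\to\nu$. Suppose that $\{D_j\phi_i\}$ is not bounded for some $j$. Then there is an analytic map $Y:U\to\g$, not identically zero, such that every $\operatorname{ad}Y(s)$ is nilpotent and $\nu_s$ is invariant under $W_s=\exp(\R Y(s))$ for almost every $s$.
\end{proposition}
\begin{proof}
Fix a ball $B$ and put $M_i=\sup_B\norm{D_j\phi_i}$. By Lemma \ref{lem:basic}(2), along a subsequence $M_i\to\infty$ and $M_i^{-1}D_j\phi_i\to Y$, where $Y$ is analytic and nonzero. The curve
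\[
c_{i,s}(\tau)=\phi_i(s+\tau e_j/M_i)\,\phi_i(s)^{-1}
\]
starts at $e$, and its logarithmic derivative is $M_i^{-1}D_j\phi_i(s+\tau e_j/M_i)$. Hence $c_{i,s}(\tau)\to\exp(\tau Y(s))$, locally uniformly in $(s,\tau)$.

Apply Lemma \ref{lem:basic}(4) to the maps $\Ad\phi_i(\cdot)\Ad\phi_i(s)^{-1}$, restricted to the line through $s$ in the direction $e_j$. It shows that $\exp(\tau\operatorname{ad}Y(s))$ is a polynomial in $\tau$. So $\operatorname{ad}Y(s)$ is nilpotent.

For $f\in C_c(U\times X)$ and large $i$, a change of variable gives
\[
\int f\dd\nu^i=\int f\big(s+\tau e_j/M_i,\ c_{i,s}(\tau)\phi_i(s)\Gamma\big)\dd s
=\int f\big(s,\exp(\tau Y(s))y\big)\dd\nu^i(s,y)+o(1).
\]
Thus $\nu$ is invariant under the flow $(s,y)\mapsto(s,\exp(\tau Y(s))y)$. The claim follows from the uniqueness of disintegration.
\end{proof}

\subsection{Non-divergence}
The following is a form of the criterion of Dani, Kleinbock and Margulis. We include its deduction for general lattices.

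\begin{proposition}\label{prop:nondiv}
Let $\Gamma$ be a lattice. There are a representation $V_0$ of $G$, with matrix coefficients polynomial in those of $\Ad$, and a $\Gamma$-invariant set $\cD\subset V_0$ bounded away from $0$, with the following property. If $\{\phi_i\}$ is tame and, for some ball $B\subset U$,
\begin{equation}\label{eq:nondiv}
\inf_i\,\inf_{v\in\cD}\,\sup_{s\in B}\norm{\phi_i(s)v}>0,
\end{equation}
then $\{\phi_i\}$ is tight. In particular it is tight if $(s_i,\phi_i(s_i)\Gamma)$ converges in $U\times X$ for some $s_i$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:basic}(1), the hypothesis of the last assertion implies \eqref{eq:nondiv}, and \eqref{eq:nondiv} for one ball implies it for all balls. So it suffices to prove tightness on small balls $B$.

Let $\bar G$ be the image of $G$ acting on the quotient of $\g$ by its largest amenable ideal. The image $\bar\Gamma$ of $\Gamma$ is a lattice in $\bar G$, and $X\to\bar G/\bar\Gamma$ is proper \cite[Lemma 6.1]{BQ}. The group $\bar G$ is semisimple, with trivial centre and no compact factors. A finite cover of $\bar G/\bar\Gamma$ is a product of spaces $G_1/\Gamma_1$ with $\Gamma_1$ irreducible, and each $\Gamma_1$ is arithmetic unless $G_1$ has rank one \cite{Ma91}. We construct a representation and a set $\cD_1$ for each factor. Then $V_0$ is the sum of the representations, and $\cD$ is the union of the sets $\Gamma\cD_1$.

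In the arithmetic case there is an adjoint semisimple $\Q$-group $\mathbf S$ with $\mathbf S(\R)^0=G_1\times K$ and $K$ compact, such that $\Gamma_1$ is commensurable with the projection of $\mathbf S(\Z)\cap\mathbf S(\R)^0$. Let $\mathfrak s_\Z$ be an $\mathbf S(\Z)$-invariant lattice in the Lie algebra of $\mathbf S$. Its $\mathbf S(\R)^0$-orbit in the space of lattices is closed. Let $\cD_1$ be the set of nonzero vectors of $\bigwedge\mathfrak s_\Z$. As $K$ is compact, $\Gamma\cD_1$ is bounded away from $0$. By Lemma \ref{lem:basic}(3) and \eqref{eq:nondiv}, the covolumes of the images under $\phi_i(s)$ of the primitive subgroups of $\mathfrak s_\Z$ are $(C,\alpha)$-good near $B$, and their suprema on $B$ are bounded below. Under these two hypotheses, \cite[Theorem 5.2]{KM} says that $\phi_i(s)\mathfrak s_\Z$ has a nonzero vector shorter than $\epsilon$ only on a set of $s\in B$ of measure $O(\epsilon^\alpha)$. This gives tightness.

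In rank one, let $\cD_1$ be the union of the $\Gamma_1$-orbits of the vectors $p_N$, where $N$ runs over the unipotent groups of representatives of the cusps. By \cite{GR}, this set is bounded away from $0$, and the sets $\{g\Gamma_1:\inf_{v\in\cD_1}\norm{gv}\ge\epsilon\}$ are compact. Also, there is $\beta>0$ such that for each $g$ at most one $v\in\cD_1$, up to sign, has $\norm{gv}\le\beta$. Decrease $\beta$ and apply Lemma \ref{lem:cover} to the functions $\beta^{-1}\norm{\phi_i(\cdot)v}$, indexed by $v$ up to sign. The first alternative is excluded by \eqref{eq:nondiv} and Lemma \ref{lem:basic}(1). The second gives tightness.
\end{proof}

\section{Ratner's theorem and linearization}\label{sec:3}

For $F\in\cL$, the vector $p_F$ is fixed by $F$, because $F$ is unimodular. If $\gamma\in\Gamma$ normalizes $F$, then $\gamma p_F=\pm p_F$, because $\gamma$ preserves the volume of $F/(F\cap\Gamma)$. We use the following results, which hold for every discrete subgroup $\Gamma$.

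\begin{theorem}\label{thm:ratner}
\begin{enumerate}
\item \textup{(\cite{R}; see \cite[\S2]{MS}.)} Let $W$ be an $\Ad$-unipotent one-parameter subgroup. Every $W$-invariant ergodic probability measure on $X$ equals $g\mu_F$ for some $F\in\cH$ and $g\in G$ with $g^{-1}Wg\subset F$.
\item \textup{(\cite[Proposition 2.1 and Theorem 3.4]{DM}.)} The class $\cH$ is countable. For $F\in\cH$, the orbit $\Gamma p_F$ is closed and discrete.
\end{enumerate}
\end{theorem}

In the next proposition the unipotent group varies with $s$, so we linearize in $U\times X$.

\begin{proposition}\label{prop:lin}
Under the hypotheses of Proposition \ref{prop:inv} there is a nontrivial $F\in\cH$ with the following properties.
\begin{enumerate}
\item For suitable $\gamma_i\in\Gamma$, the family $\{\phi_i\gamma_ip_F\}$ is bounded.
\item If $F$ is normal in $G$, then $\nu_s$ is $F$-invariant for almost every $s$.
\end{enumerate}
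\end{proposition}
\begin{proof}
For $F\in\cH$ put
\[
T_F=\{(s,g\Gamma):Y(s)\wedge v=0\text{ for some }v\in g\Gamma p_F\}.
\]
Note that $Y(s)\wedge gp_F=0$ means $W_s\subset gFg^{-1}$. By Theorem \ref{thm:ratner}, the countably many sets $T_F$ carry $\nu$. Choose $F$ of least dimension with $\nu(T_F)>0$. Since $Y(s)\ne0$ almost everywhere, $F$ is nontrivial.

For $\nu$-almost every $(s,y)$, the closure of $W_sy$ is the support $Ly$ of the ergodic component of $\nu_s$ at $y$. Here $L$ is a conjugate of some $F'\in\cH$, and $(s,y)\in T_{F'}$. By the choice of $F$, we have $\dim L\ge\dim F$ almost everywhere. Suppose that $y=g\Gamma$ and $Y(s)\wedge gp_F=0$. The orbit $gFg^{-1}y$ is closed and $W_s$-invariant, so it contains $Ly$. As $\Gamma$ is countable and $L$ is connected, $L\subset gFg^{-1}$. Therefore
\begin{equation}\label{eq:L}
L=gFg^{-1}.
\end{equation}

If $F$ is normal, then $Y(s)\in\f$ on a set of positive measure, and hence for all $s$. Then \eqref{eq:L} gives $L=F$ almost everywhere. This proves (2).

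In general, \eqref{eq:L} shows that at almost every point of $T_F$ the vector $v$ in the definition of $T_F$ is unique up to sign. Choose a compact set $\mathcal C\subset T_F$ with $\nu(\mathcal C)>0$ on which $v$ is unique up to sign and has norm at most some $R_0$. We may assume that $\mathcal C$ lies over the interior of a ball $B$ such that all the functions $\norm{\phi_i(\cdot)v}$ and $\norm{Y(\cdot)\wedge\phi_i(\cdot)v}$ are $(C,\alpha)$-good on $2B$. Choose $R>2R_0$ so large that $\eta=2R_0/R$ satisfies $c_dC\eta^\alpha|B|<\nu(\mathcal C)/2$. For $\beta>0$ put
\[
Q(s,v)=\max\big(\norm v/R,\ \norm{Y(s)\wedge v}/\beta\big).
\]

We claim that for small $\beta$ there is an open set $\mathcal O$, with $\mathcal C\subset\mathcal O\subset B\times X$, such that the following holds at each $(s,g\Gamma)\in\mathcal O$: up to sign exactly one $v\in g\Gamma p_F$ has $Q(s,v)\le1$, and this $v$ has $Q(s,v)<\eta$. The existence of a $v$ with $Q(s,v)<\eta$ is an open condition which holds on $\mathcal C$. If uniqueness failed, there would be $\beta_k\to0$ and $(s_k,g_k)\to(s,g)$ with $(s,g\Gamma)\in\mathcal C$, together with $v_k\ne\pm v_k'$ in $\Gamma p_F$ such that $Q(s_k,g_kv_k)\le1$ and $Q(s_k,g_kv'_k)\le1$ for $\beta=\beta_k$. These vectors are bounded, so by discreteness they are constant along a subsequence. In the limit they contradict uniqueness on $\mathcal C$. This proves the claim.

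For large $i$, the set $E=\{s:(s,\phi_i(s)\Gamma)\in\mathcal O\}$ has measure greater than $\nu(\mathcal C)/2$. Apply Lemma \ref{lem:cover} to $E$ and the functions $s\mapsto Q(s,\phi_i(s)v)$, with $v\in\Gamma p_F$ taken up to sign. The second alternative is impossible. So for some $\gamma_i$ we have $\norm{\phi_i(\cdot)\gamma_ip_F}\le R$ on a ball in $2B$ of the same radius as $B$. Now (1) follows from Lemma \ref{lem:basic}(1).
\end{proof}

\section{Some lemmas on analytic families}\label{sec:4}

\subsection{Proof of the Basic Lemma}\label{sec:basic}
Fix a point of $U$, which we take to be $0$. We first show that the data in Definition \ref{def:tame} can be chosen so that $U_0$ is connected and, for some $\ell$,
\begin{equation}\label{eq:jet}
\max_{|\alpha|\le\ell}\norm{\partial_s^\alpha\Theta(s,\lambda)}\ge1\qquad(s\in U_0,\ \lambda\in P_0).
\end{equation}

Fix $\lambda_0\in P_0$ and a basis $\{v_k\}$ of $V$, and expand $\Theta(s,\lambda)=\sum_{\alpha,k}a_{\alpha,k}(\lambda)s^\alpha v_k$. We work in the Noetherian local ring of analytic germs at $(0,\lambda_0)$, with maximal ideal $\mathfrak m$. Choose $\ell$ so that the ideal $I$ generated by all the $a_{\alpha,k}$ is generated by those with $|\alpha|\le\ell$. Let $J$ be the ideal generated by the monomials in $s$ of degree $\ell+1$. The coordinates of $\Theta-\sum_{|\alpha|\le\ell,\,k}a_{\alpha,k}s^\alpha v_k$ lie in $IJ+\mathfrak m^N$ for every $N$. By Krull's intersection theorem they lie in $IJ$. So near $(0,\lambda_0)$,
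\[
\Theta(s,\lambda)=\sum_{|\alpha|\le\ell,\ k}a_{\alpha,k}(\lambda)\big(s^\alpha v_k+h_{\alpha,k}(s,\lambda)\big),
\]
where the $h_{\alpha,k}$ are analytic and vanish to order $\ell+1$ at $s=0$. Replace the finitely many coefficients $a_{\alpha,k}(\lambda)$ by new parameters on a unit sphere, and absorb their norm into $M$. The new family has nonzero $\ell$-jet at $s=0$ for all values of the parameters. Cover $P_0$ by finitely many compact neighbourhoods of this kind and take their disjoint union. After shrinking $U_0$ and rescaling $\Theta$, we get \eqref{eq:jet}.

For a ball $B\subset U_0$, the function $\lambda\mapsto\sup_B\norm{\Theta(\cdot,\lambda)}$ is continuous. It is positive on $P_0$, by \eqref{eq:jet} and analyticity. Hence $M\ll\sup_B\norm f$. On the other hand, the $C^k$ norm of $f$ on a compact subset of $U_0$ is $O(M)$. Part (1) follows by joining points with chains of such neighbourhoods; for the uniformity in $B$, note that each ball of radius at least $r$ in $K$ contains one of finitely many fixed balls. If $\cE$ is uniformly bounded on a ball, then the numbers $M$ are bounded, and we can regard $M$ as one more parameter. This gives (2), with the Arzel\`a--Ascoli theorem.

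Now let $Q$ be a cube of small side $r$ near $0$. Let $T$ be the Taylor polynomial of degree $\ell$ of $f\ne0$ at the centre of $Q$. By \eqref{eq:jet}, $\sup_Q\norm T\gg Mr^\ell$, whereas $\sup_Q\norm{f-T}\ll Mr^{\ell+1}$. Therefore
\begin{equation}\label{eq:taylor}
\sup_Q\norm{f-T}\ll r\sup_Q\norm f .
\end{equation}
This proves (4).

By compactness of the unit sphere in the space of polynomials of degree at most $\ell$, there is $\kappa\in(0,1)$ such that $|\{s\in Q:\norm{T(s)}\le2\kappa\sup_Q\norm T\}|<2^{-d}|Q|$ for all $T\neq0$ and all $Q$. By \eqref{eq:taylor}, for all small cubes near $0$,
\begin{equation}\label{eq:half}
|\{s\in Q:\norm{f(s)}\le\kappa\sup\nolimits_Q\norm f\}|<2^{-d}|Q| .
\end{equation}
In particular, the supremum of $\norm f$ on each dyadic child of $Q$ exceeds $\kappa\sup_Q\norm f$. Normalize $\sup_Q\norm f=1$, and let $A_k$ be the union of the maximal dyadic subcubes on which $\norm f\le\kappa^{2k}$. On each such subcube $Q'$ we have $\sup_{Q'}\norm f>\kappa^{2k+1}$. So \eqref{eq:half} gives $|A_{k+1}\cap Q'|\le|Q'|/2$, and hence $|A_k|\le2^{-k}|Q|$. By continuity, $A_k$ contains $\{s\in Q:\norm{f(s)}<\kappa^{2k}\}$. This is the $(C,\alpha)$-good inequality for cubes. It follows for balls by passing to circumscribed cubes. This proves (3). \qed

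\subsection{Passing to a subgroup}
\begin{lemma}\label{lem:norm}
Let $\{\phi_i\}$ be tame and let $F\in\cH$. Suppose that $\{\phi_i\gamma_ip_F\}$ is bounded and that $(s_i,\phi_i(s_i)\Gamma)$ converges in $U\times X$. Then along a subsequence there are $\gamma_i'\in\Gamma$ such that $\gamma'_ip_F=\gamma_ip_F$ and $\phi_i(s_i)\gamma'_i$ converges in $G$.
\end{lemma}
\begin{proof}
Choose $\beta_i\in\Gamma$ so that $\phi_i(s_i)\beta_i$ converges. The vectors $\beta_i^{-1}\gamma_ip_F$ are bounded. So along a subsequence they equal a fixed vector $\beta p_F$, with $\beta\in\Gamma$. Take $\gamma_i'=\beta_i\beta$.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $\{\phi_i\}$ be tame, with $s_i\to s_0\in U$ and $\phi_i(s_i)\to g_0$. Let $L$ be a closed connected subgroup. Assume one of the following.
\begin{enumerate}
\item[(a)] The families $\{\phi_ip_L\}$ and $\{D_j\phi_i\wedge\phi_ip_L\}$ are bounded.
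\item[(b)] $L$ is the identity component of the stabilizer of a vector $v\in\bigwedge\g$, and $\{\phi_iv\}$ is bounded.
\end{enumerate}
Then along a subsequence, on a connected neighbourhood of $s_0$, we have $\phi_i=\xi_i\psi_i$. Here $\xi_i=\Xi(\cdot,\lambda_i)$, with $\Xi$ analytic and $\lambda_i$ convergent. The sequence $\{\psi_i\}$ is tame, takes values in $L$, and satisfies $\psi_i(s_i)=e$.
\end{lemma}
\begin{proof}
We first find, near $s_0$ and along a subsequence, maps $Y_{i,j}=\Theta_j(\cdot,\lambda_i)$ into $\g$, with $\Theta_j$ analytic and $\lambda_i$ convergent, such that
\begin{equation}\label{eq:Y}
D_j\phi_i(s)-Y_{i,j}(s)\in\Ad(\phi_i(s))\,\mathrm{Lie}(L).
\end{equation}

In case (a), put $w_i=\phi_ip_L$ and fix an inner product on $\g$. Let $Y_{i,j}$ be the component of $D_j\phi_i$ orthogonal to $\Ad(\phi_i)\mathrm{Lie}(L)$. Up to sign, it is $\norm{w_i}^{-2}$ times the contraction of $D_j\phi_i\wedge w_i$ with $w_i$. Since $w_i(s_i)\to g_0p_L\ne0$, the maps $w_i$ stay away from $0$ near $s_0$. So $Y_{i,j}$ has the required form, by Lemma \ref{lem:basic}(2).

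In case (b), put $w_i=\phi_iv$. Let $\mathfrak q$ be a complement in $\g$ to the stabilizer of $g_0v$. For $w$ near $g_0v$, the map $\mathfrak q\ni Y\mapsto Y\cdot w$ has a left inverse $A(w)$ which is analytic in $w$. If also $w\in Gv$, then $\mathfrak q\cdot w=\g\cdot w$, by comparing dimensions. Put $Y_{i,j}=A(w_i)\partial_jw_i$. It has the required form, by Lemma \ref{lem:basic}(2). Moreover $Y_{i,j}\cdot w_i=\partial_jw_i=D_j\phi_i\cdot w_i$, which gives \eqref{eq:Y}.

For $s$ near $s_0$, put $s(\tau)=s_i+\tau(s-s_i)$ and solve
\[
c'(\tau)c(\tau)^{-1}=\sum_j(s-s_i)_j\,Y_{i,j}(s(\tau)),\qquad c(0)=\phi_i(s_i).
\]
Define $\xi_i(s)=c(1)$. This depends analytically on $s$ and on the convergent parameters $(s_i,\lambda_i,\phi_i(s_i))$. The curve $k(\tau)=c(\tau)^{-1}\phi_i(s(\tau))$ starts at $e$, and $k^{-1}k'\in\mathrm{Lie}(L)$ by \eqref{eq:Y}. So $\psi_i=\xi_i^{-1}\phi_i$ takes values in $L$. It is a product of tame sequences, and hence tame.
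\end{proof}

\section{Proof of the equidistribution results}\label{sec:5}

\subsection{The inductive step}
\begin{definition}
A group $F\in\cL$ \emph{traps} $\{\phi_i\}$ if there are a subsequence, elements $\gamma_i\in\Gamma$ and a ball in $U$ on which the maps $s\mapsto\phi_i(s)\gamma_iF\in G/F$ converge in the $C^1$ topology.
\end{definition}

Suppose that $\phi_i\gamma_i=\xi_i\psi_i$ as in Lemma \ref{lem:factor}. Then a subgroup of $L$ which traps $\{\psi_i\}$ in $L/(L\cap\Gamma)$ also traps $\{\phi_i\}$. If moreover $L\Gamma/\Gamma$ is closed and $\{\phi_i\}$ is tight, then $\{\psi_i\}$ is tight in $L/(L\cap\Gamma)$. Indeed, this space is then embedded in $X$ as a closed subset.

\begin{proposition}\label{prop:ind}
Let $\{\phi_i\}$ be tame and tight, with $\nu^i\to\nu$. Then either $\Gamma$ is a lattice and $\nu=\Leb\otimes\mu_G$, or some proper subgroup $F\in\cL$ traps $\{\phi_i\}$.
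\end{proposition}
\begin{proof}
We use induction on $\dim G$; the case $\dim G=0$ is trivial. By tightness, we may pass to a subsequence along which $(s_i,\phi_i(s_i)\Gamma)$ converges for some $s_i$. If all the families $\{D_j\phi_i\}$ are bounded, choose $\gamma_i$ so that $\phi_i(s_i)\gamma_i$ converges. Lemma \ref{lem:factor}(a) then shows that the trivial group traps the sequence. Otherwise, let $F$ and $\gamma_i$ be given by Proposition \ref{prop:lin}.

\emph{Case 1: $F$ is not normal.} Let $N$ be the stabilizer of $p_F$ and let $L=N^0$, so that $\dim L<\dim G$. The set $N\Gamma=\{g:g^{-1}p_F\in\Gamma p_F\}$ is closed. Hence the connected component $L\Gamma/\Gamma$ of $N\Gamma/\Gamma$ is closed. By Lemmas \ref{lem:norm} and \ref{lem:factor}(b), we may write $\phi_i\gamma_i=\xi_i\psi_i$ on some open ball, where $\{\psi_i\}$ is tame and tight in $L/(L\cap\Gamma)$. Apply the inductive hypothesis to a subsequence of $\{\psi_i\}$. Either $L\in\cL$, and then $L$ traps $\{\phi_i\}$; or a proper subgroup of $L$ traps $\{\psi_i\}$, and hence $\{\phi_i\}$.

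\emph{Case 2: $F$ is normal.} Then almost every $\nu_s$ is $F$-invariant. Since $F\Gamma$ is closed, the image $\bar\Gamma$ of $\Gamma$ in $\bar G=G/F$ is discrete. The projected sequence is tame and tight, and $\dim\bar G<\dim G$. The fibres of $X\to\bar G/\bar\Gamma$ are $F$-orbits, each with a unique invariant probability measure. Hence an $F$-invariant probability measure on $X$ is determined by its projection.

If the projection of $\nu$ is $\Leb\otimes\mu_{\bar G}$, then for almost every $s$ and all $g\in G$ the $F$-invariant measures $g\nu_s$ and $\nu_s$ have the same projection. So $\nu_s$ is $G$-invariant, and the first alternative holds. Otherwise, by induction, a proper subgroup $\bar F'$ traps the projected sequence. Its preimage $F'$ is closed, connected and proper. It belongs to $\cL$, because $F\cap\Gamma$ is a lattice in $F$ and $\bar F'\cap\bar\Gamma$ is a lattice in $\bar F'$. Since $G/F'=\bar G/\bar F'$, the group $F'$ traps $\{\phi_i\}$.
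\end{proof}

\subsection{The limit measures}
In the rest of this section $\Gamma$ is a lattice. We prove Theorem \ref{thm:main} and Corollary \ref{cor:crit} for every tame sequence.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Pass to a subsequence such that $\nu^i\to\nu$ and the graphs converge, in the sense of (3), to a closed set $Z\subset U\times X$. This is possible because $U\times X$ is second countable. If $Z$ is empty, the sequence diverges. Suppose that $Z\ne\emptyset$. Then the sequence is tight, by Proposition \ref{prop:nondiv}.

The group $G$ traps the sequence. Choose a trapping group $F\in\cL$ of least dimension, and pass to the corresponding subsequence and elements $\gamma_i$. The maps $gF\mapsto gp_F$ on $G/F$ and $Y\cdot gF\mapsto Y\wedge gp_F$ on its tangent bundle are well defined and continuous. So \eqref{eq:star} holds on the trapping ball. By Lemma \ref{lem:basic}(1) it holds on every ball in $U$.

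\emph{Step 1.} Suppose that $s_i\to s_0\in U$, that $\gamma'_ip_F=\gamma_ip_F$, and that $\phi_i(s_i)\gamma'_i$ converges along a subsequence. Lemma \ref{lem:factor}(a) gives $\phi_i\gamma_i'=\xi_i\psi_i$ on a neighbourhood $U_0$ of $s_0$. Here $\xi_i$ converges to an analytic map $\xi$, and $\{\psi_i\}$ is tame and tight in $F/(F\cap\Gamma)$. By minimality, no proper subgroup of $F$ traps $\{\psi_i\}$. So $\{\psi_i\}$ is equidistributed in $F/(F\cap\Gamma)$, by Proposition \ref{prop:ind}. Hence
\[
\nu_s=\xi(s)\mu_F\quad\text{for almost every }s\in U_0 .
\]
The inclusion $\phi_i(s)\Gamma\in\xi_i(s)F\Gamma/\Gamma$ holds for \emph{every} $s\in U_0$. So over $U_0$ we have
\[
Z\subset\{(s,y):y\in\xi(s)F\Gamma/\Gamma\}=\supp\nu\subset Z .
\]
Thus (1), (2) and (3) hold over $U_0$.

We record one consequence of the equidistribution of $\{\psi_i\}$:
\begin{itemize}
\item[($\dagger$)] Let $q$ be a continuous map from $F/(F\cap\Gamma)$ to a manifold. If $q(\psi_i(s)\Gamma)$ converges for almost every $s\in U_0$, along some fixed subsequence, then $q$ is constant.
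\end{itemize}
Indeed, the limit has the distribution $q_*\mu_F$ on every ball in $U_0$. By Lebesgue's differentiation theorem it is almost everywhere constant. So $q_*\mu_F$ is a point mass, and $\mu_F$ has full support.

\emph{Step 2: $F\in\cH$.} By tightness, choose $s_i$ in the trapping ball with $\phi_i(s_i)\Gamma$ bounded. Write $\phi_i(s_i)\gamma_i=k_if_i$, with $k_i$ bounded and $f_i\in F$. Then $f_i$ is bounded modulo $F\cap\Gamma$. So Step 1 applies, with some $\gamma_i'\in\gamma_i(F\cap\Gamma)$.

By Chevalley's theorem, the Zariski closure of $\Ad(F\cap\Gamma)$ is the stabilizer of a line $\R v$ in a representation $\rho$ of $\mathrm{GL}(\g)$. After twisting by a power of the determinant, we may assume that $\rho$ is polynomial. The maps $\rho(\Ad\psi_i)v$ form a tame family. By Lemma \ref{lem:basic}(2), suitable multiples of them converge along a subsequence to a nonzero analytic map. Hence ($\dagger$) applies to the map $q(f\Gamma)=[\rho(\Ad f)v]$ into projective space. So $\Ad F$ fixes the line, which means that $F\in\cH$.

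\emph{Step 3.} Let $U'$ be the projection of $Z$ to $U$. It has full measure, by tightness. Since $F\in\cH$, Lemma \ref{lem:norm} shows that Step 1 applies at every $s_0\in U'$. Hence $U'$ is open and (1), (2), (3) hold. The local descriptions agree on overlaps, because $\xi(s)\mu_F$ is the homogeneous measure on the fibre of $Z$ over $s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:crit}]
Suppose that the two conditions hold, and apply Theorem \ref{thm:main} to any subsequence. The group $F$ which it provides satisfies \eqref{eq:star}. So $F=G$, and the limit is $\Leb\otimes\mu_G$.

Conversely, suppose that the sequence is equidistributed. Then no subsequence diverges. If a proper $F\in\cH$ satisfied \eqref{eq:star}, Lemmas \ref{lem:norm} and \ref{lem:factor}(a) would give $\phi_i(s)\Gamma\in\xi_i(s)F\Gamma/\Gamma$ on some ball, along a subsequence, with $\xi_i\to\xi$. Over that ball, $\Leb\otimes\mu_G$ would be supported on the null set $\{(s,y):y\in\xi(s)F\Gamma/\Gamma\}$. This is absurd.
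\end{proof}

\begin{lemma}\label{lem:ae}
Let $\phi_i:U\to G$ be continuous, with $\nu^i\to\int\delta_s\otimes\nu_s\dd s$. Then for almost every $s$, each point of $\supp\nu_s$ is an accumulation point of $\{\phi_i(s)\Gamma\}$.
\end{lemma}
\begin{proof}
Fix an open set $O\subset X$, a ball $B$ and an index $i_0$. Let $A=\{s\in B:\phi_i(s)\Gamma\notin O\text{ for all }i\ge i_0\}$. Approximate $1_A$ in $L^1$ by continuous functions. For $f\in C_c(O)$ we get
\[
\int_A\int f\dd\nu_s\dd s=\lim_i\int_Af(\phi_i(s)\Gamma)\dd s=0 .
\]
So $\nu_s(O)=0$ for almost every $s\in A$. Now let $O$, $B$ and $i_0$ run over countable families.
\end{proof}

\subsection{Smooth maps}
\begin{proof}[Proof of Theorem \ref{thm:smooth}]
If $\varphi$ is expanding at $s_0$, then $\mathrm d\varphi$ does not vanish to infinite order at $s_0$; to see this, take $v\in u(-\varphi(s_0))V^-$. A smooth function vanishes to infinite order at every density point of its zero set. So $\mathrm d\varphi\ne0$ almost everywhere. By Vitali's covering theorem, it suffices to treat all small balls near a point $s_0$ at which $\varphi$ is expanding and $\mathrm d\varphi\ne0$.

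Let $V=V_0\oplus\bigwedge\g$, with $V_0$ as in Proposition \ref{prop:nondiv}. Write $V=V^H\oplus V'$ and $v=v^H+v'$, where $V'$ is the sum of the nontrivial irreducible representations of $H$ in $V$. By finite dimensionality and continuity, there are $\ell\ge1$ and a ball $B_0$ centred at $s_0$ such that, for $s\in B_0$, we have $\mathrm d\varphi(s)\ne0$ and
\[
\max_{|\alpha|\le\ell}\norm{\partial^\alpha(u(\varphi(s))v')^+}\gg\norm{v'}\qquad(v'\in V').
\]
Let $\kappa$ and $\kappa'$ be the least and the greatest positive exponents of $a(t)$ on $V$. Put $\rho(t)=e^{-\kappa t/2\ell}$, and choose $k\ge\ell$ such that $e^{\kappa't}\rho(t)^{k+1}\to0$.

Take any $s_i\in B_0$ and $t_i\to\infty$, and put $\rho_i=\rho(t_i)$. Let $P_i$ be the Taylor polynomial of degree $k$ at $0$ of $\tau\mapsto\varphi(s_i+\rho_i\tau)$. Write $x=g\Gamma$. The sequence $\phi_i(\tau)=a(t_i)u(P_i(\tau))g$ is tame on $\R^d$, since $\Ad\phi_i$ and $D_j\phi_i$ are polynomials of bounded degree. For $\tau$ in the unit ball $B_1$,
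\begin{equation}\label{eq:approx}
a(t_i)u(\varphi(s_i+\rho_i\tau))g=u(o(1))\,\phi_i(\tau).
\end{equation}
The polynomial $(u(P_i(\tau))v')^+$ has bounded degree, and one of its coefficients is $\gg\rho_i^\ell\norm{v'}$. Therefore
\begin{equation}\label{eq:grow}
\sup_{\tau\in B_1}\norm{a(t_i)u(P_i(\tau))v}\gg\norm{v^H}+e^{\kappa t_i/2}\norm{v'}\qquad(v\in V).
\end{equation}
By Proposition \ref{prop:nondiv}, $\{\phi_i\}$ is tight.

Suppose that $F\in\cH$ satisfies \eqref{eq:star} along a subsequence. By \eqref{eq:grow} and discreteness, we may assume that $g\gamma_ip_F$ is a constant vector $v=g\gamma p_F$ which is fixed by $H$. So $H$ normalizes $F'=g\gamma F\gamma^{-1}g^{-1}$. Regard $\M(m\times n,\R)$ as the Lie algebra of the image of $u$. The second term of \eqref{eq:star}, at $\tau=0$, shows that $\rho_i\,a(t_i)(\partial_j\varphi(s_i)\wedge v)$ is bounded. Since $\partial_j\varphi(s_i)\wedge v\in V^+$ and $\rho_ie^{\kappa t_i}\to\infty$, we get $\partial_j\varphi(s_i)\wedge v\to0$. At a limit point of $\{s_i\}$, all the $\partial_j\varphi$ therefore lie in $\mathrm{Lie}(F')$, and one of them is nonzero. So $\mathrm{Lie}(F')\cap\mathrm{Lie}(H)$ is a nonzero ideal of $\mathrm{Lie}(H)$, and $H\subset F'$. As $F'x$ is closed and $Hx$ is dense, $F=G$.

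By Corollary \ref{cor:crit}, $\{\phi_i\}$ is equidistributed. The sequences $s_i$ and $t_i$ were arbitrary. So by \eqref{eq:approx}, the average of $f(a(t)u(\varphi(\cdot))x)$ over $s+\rho(t)B_1$ tends to $\int f\dd\mu_G$, uniformly in $s\in B_0$. Integrating over $s$ in a ball $B\subset B_0$, and using $\rho(t)\to0$, we obtain the first assertion.

For the second assertion, take $G=H$ and $\Gamma=\SL(m+n,\Z)$. By Lemma \ref{lem:ae}, almost every trajectory $a(t)u(\varphi(s))\Z^{m+n}$ accumulates at $\Z^{m+n}$.
\end{proof}

\section{Obstructions to non-improvability}\label{sec:6}

From now on $G=H$ and $\Gamma=\SL(m+n,\Z)$, so that $X$ is the space of unimodular lattices. For an analytic map $\varphi$, let $\Omega_s$ be the set of all limits of sequences $a(t_i)u(\varphi(s_i))\Gamma$ with $t_i\to\infty$ and $s_i\to s$. By Mahler's criterion, $\Dir_\varphi(s)$ is the maximum of $\delta$ on $\Omega_s$, and it is $0$ if $\Omega_s$ is empty.

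\subsection{The Dirichlet constant}
\begin{proof}[Proof of Theorem \ref{thm:dir}]
By its definition, $\Dir_\varphi$ is upper semicontinuous and $\Dir(\varphi(s))\le\Dir_\varphi(s)$. Let $r>0$ and suppose that $\Dir_\varphi(s_0)>r$. Choose $y\in\Omega_{s_0}$ with $\delta(y)>r$, and apply Theorem \ref{thm:main} to a sequence of times which realizes $y$. This sequence does not diverge. By part (3) of the theorem, $s_0\in U'$ and $y=\xi(s_0)y_0$ for some $y_0\in F\Gamma/\Gamma$.

For $s$ near $s_0$ we have $\delta(\xi(s)y_0)>r$ and $\xi(s)y_0\in\supp\nu_s\subset\Omega_s$. Thus the set $\{\Dir_\varphi>r\}$ is open, and $\Dir_\varphi$ is continuous. By Lemma \ref{lem:ae}, $\Dir(\varphi(s))>r$ for almost every $s$ near $s_0$. Countably many such neighbourhoods cover $\{\Dir_\varphi>r\}$. Letting $r$ run over the positive rationals, we obtain equality almost everywhere.

Finally, if $\Dir(\varphi(s))=1$ on a dense set, then $\Dir_\varphi\equiv1$ by continuity. The converse is trivial.
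\end{proof}

\subsection{The zero-one law for stable maps}
By the theorem of Haj\'os \cite{H} (see also \cite{KW}), the set $\{\delta=1\}$ is the union of the orbits $N\Gamma/\Gamma$, where $N$ runs over the conjugates of the upper unitriangular group by permutation matrices. We also use that the orbits of such a group $N$, in a representation of $G$, are real algebraic sets. Indeed, the complex orbits of a unipotent group are Zariski closed \cite[Proposition 4.10]{B}. The real points of the complex orbit of a real vector form one real orbit, because the stabilizer is unipotent and so has trivial Galois cohomology.

\begin{proof}[Proof of Theorem \ref{thm:01}(1)]
Let $V$ be a representation of $G$ and let $B\subset U$ be a ball. By stability and analyticity, $v\mapsto\sup_{s\in B}\norm{(u(\varphi(s))v)^++(u(\varphi(s))v)^0}$ is a norm on $V$. Hence
\begin{equation}\label{eq:stable}
\sup_{s\in B}\norm{a(t)u(\varphi(s))v}\gg\norm v\qquad(t\ge0,\ v\in V).
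\end{equation}
Take any $t_i\to\infty$. By Proposition \ref{prop:nondiv}, the sequence $\phi_i=a(t_i)u(\varphi(\cdot))$ is tight. Let $F$, $U'$ and $\gamma_i$ be as in the proof of Theorem \ref{thm:main}, and let $\psi_i$ be as in Step 2 of that proof. The matrix entries of $\psi_i$ form a tame family.

\emph{The group $F$ is algebraic.} Let $\mathbf L$ be the Zariski closure of $F\cap\Gamma$ in $\SL_{m+n}$. It is a $\Q$-group. Since $F\in\cH$ is connected and the centre of $\SL_{m+n}$ is finite, $F$ lies in the identity component of $\mathbf L$. So $\mathbf L$ is connected and $F$ is Zariski dense in it. Consequently $\f$ contains the derived algebra of $\mathrm{Lie}(\mathbf L(\R))$ \cite[Corollary 7.9]{B}. Write $\mathbf L/[\mathbf L,\mathbf L]=\mathbf T\times\mathbf V$, with $\mathbf T$ a torus and $\mathbf V$ a vector group. Let $\pi:\mathbf L\to\mathbf T$ be the projection, which is defined over $\Q$.

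For a character $\chi$ of $\mathbf T$, the complex functions $f_i=\chi(\pi(\psi_i))$ and $1/f_i$ are polynomials in the entries of $\psi_i$. So they form tame families. Along a subsequence, suitable multiples of $f_i$ and of $1/f_i$ converge to nonzero analytic functions. The product of the two limits is constant, so neither limit has a zero. Since $f_i(s_i)=1$, the functions $f_i$ themselves converge to a function without zeros. Thus $\pi(\psi_i(s))$ converges in $\mathbf T(\R)$ along a subsequence.

The group $\pi(F\cap\Gamma)$ lies in an arithmetic subgroup of $\mathbf T$, so it is discrete. Apply ($\dagger$) to the map from $F/(F\cap\Gamma)$ to $\mathbf T(\R)/\pi(F\cap\Gamma)$. It shows that $\pi(F)$ is trivial, and hence so is $\mathbf T$. The image of $F$ in $\mathbf V(\R)$ is a Zariski dense subspace, so it is all of $\mathbf V(\R)$. Therefore $F$ is the identity component of $L=\mathbf L(\R)$. As $\mathbf L$ has no nontrivial character, Chevalley's theorem shows that $L$ is the stabilizer of a rational vector $v$ in a $\Q$-representation $V$ of $\SL_{m+n}$. The orbit $\Gamma v$ is closed and discrete.

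\emph{The limit sets.} Since $F$ traps the sequence, $\phi_i\gamma_iv$ is bounded on a ball. By \eqref{eq:stable}, $\gamma_iv$ is constant along a subsequence. After conjugating $F$ by an element of $\Gamma$, we may assume that $\gamma_iv=v$. It follows that $(u(\varphi(s))v)^+\equiv0$. So as $t\to\infty$,
\[
a(t)u(\varphi(s))v\longrightarrow w(s):=(u(\varphi(s))v)^0,
\]
locally uniformly on $U$, and $w$ is analytic. By discreteness of $\Gamma v$, we have $w(s)\in g\Gamma v$ whenever $g\Gamma\in\Omega_s$.

Suppose that $\Dir_\varphi=1$ on a set $E$ of positive measure. By Theorem \ref{thm:dir}, it suffices to prove that $\Dir_\varphi=1$ on $U'$. By Haj\'os's theorem and countability, there are $N$ and $\gamma\in\Gamma$ such that $w(s)\in N\gamma v$ on a set of positive measure. Since $N\gamma v$ is algebraic, $w(U)\subset N\gamma v\subset Gv$.

The orbit $Gv$ is locally closed and homeomorphic to $G/L$, and $G/F\to G/L$ is a finite covering. The maps $s\mapsto a(t)u(\varphi(s))F$ depend continuously on $t$. Therefore they converge locally uniformly, as $t\to\infty$, to a continuous lift $\zeta:U\to G/F$ of $w$. It follows that $\Omega_s\subset\zeta(s)\Gamma/\Gamma$ for every $s$; the right side is a translate of $F\Gamma/\Gamma$. For $s\in U'$ equality holds, because $\Omega_s$ contains $\supp\nu_s$, which is a closed submanifold of the same dimension.

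By Haj\'os's theorem again, there are $N$ and $\gamma$ (possibly new ones) such that $\zeta(s)\in N\gamma F/F$ on a subset of $E$ of positive measure. As before, $w(U)\subset N\gamma v$. The preimage of $N\gamma v$ in $G/F$ is a finite union of $N$-orbits, each of which is open in the preimage. As $U$ is connected, $\zeta(U)\subset N\gamma F/F$. So $\Omega_s$ meets $N\Gamma/\Gamma$ for every $s\in U'$, as required.
\end{proof}

\subsection{A line without the zero-one law}
We take $m=1$, $n=3$ and the standard weights. The line is obtained by successive approximation, in the manner of Khintchine's construction of singular systems. For $y\in\R^3$ and $x=(q,p)\in\Z\times\Z^3$, put $L_y(x)=q+y\cdot p$. Then
\[
\Lambda(y,T):=a(\log T)u(y)\Z^4=\{(T^3L_y(x),\,p/T):x\in\Z^4\}.
\]
Here $\norm\cdot$ is the supremum norm.

\begin{lemma}\label{lem:step}
Let $b,c\in\R^3$ with $|c_2|,|c_3|<|c_1|$. Let $x=(q,p)$ be primitive, with $p\ne0$ and $L_b(x)=c\cdot p=0$. Let $|\sigma|\ge1$ and $\epsilon>0$. Then there are arbitrarily large $T$, vectors $b',c'$ within $\epsilon$ of $b,c$, and a primitive $x'=(q',p')$, such that
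\begin{enumerate}
\item $\delta(\Lambda(b'+\sigma c',T))>1-\epsilon$;
\item $L_{b'}(x)=0$ and $c'\cdot p=\sigma^{-1}T^{-3}$;
\item $L_{b'}(x')=c'\cdot p'=0$ and $0<\norm{p'}\le2T$.
\end{enumerate}
\end{lemma}
\begin{proof}
The vectors $(1,0,0)$, $(-c_2/c_1,1,0)$ and $(-c_3/c_1,0,1)$ generate a lattice $\Delta^*$ with $\delta(\Delta^*)=1$. One of the last two vectors is not parallel to $p$; call it $f$. Then $\norm f=1$ and $c\cdot f=0$.

Put $y=b+\sigma c$. For $z\in p^\perp$, put $y_1=y+z+T^{-3}p/(p\cdot p)$. Then $L_{y_1}(x)=T^{-3}$, so $(1,p/T)\in\Lambda(y_1,T)$. Define $h(\theta,w)=(\theta,w-\theta p/T)$ on $\R\times\R^3$. The lattice $h\Lambda(y_1,T)$ contains the primitive vector $(1,0)$. Let $\mathrm{pr}$ be the orthogonal projection to $p^\perp$. The projection of $h\Lambda(y_1,T)$ to $\R^3$ consists of the vectors
\[
T^{-1}\mathrm{pr}(\tilde p)-T^2\big(L_y(\tilde x)+z\cdot\mathrm{pr}(\tilde p)\big)p,\qquad\tilde x=(\tilde q,\tilde p)\in\Z^4 .
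\]
So it equals $A_T\,n(z)\Delta$. Here $A_T$ acts by $T^2$ on $\R p$ and by $T^{-1}$ on $p^\perp$, and $n(z)w=w-(z\cdot w)p$. The unimodular lattice $\Delta=\{\mathrm{pr}(\tilde p)-L_y(\tilde x)p:\tilde x\in\Z^4\}$ does not depend on $z$ or $T$.

The group $n(p^\perp)$ is the expanding horospherical subgroup of $A_T$ in $\SL(3,\R)$. So $A_T\,n(z)\Delta$ becomes equidistributed as $T\to\infty$, when $z$ ranges over any ball \cite[Theorem 2.2]{KW}. We may therefore let $T\to\infty$ and $z\to0$ in such a way that
\[
A_T\,n(z)\Delta=g\Delta^*,\qquad g\to e .
\]
Choose $x'=(q',p')\in\Z^4$ whose image in $h\Lambda(y_1,T)$ is $(\theta,gf)$, with $0\le\theta<1$. Then $L_{y_1}(x')=\theta T^{-3}$ and $p'/T\to f$. Since $f$ is not parallel to $p$, there is $z'\in p^\perp$ with $z'\cdot p'=-\theta T^{-3}$ and $z'=O(T^{-4})$. Put $y_2=y_1+z'$. Then $L_{y_2}(x)=T^{-3}$ and $L_{y_2}(x')=0$.

With the bounded element $u_0=u(T^4z')$, we have
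\[
\Lambda(y_2,T)=(u_0h^{-1}u_0^{-1})\;u_0h\Lambda(y_1,T).
\]
The first factor tends to $e$. The lattice $u_0h\Lambda(y_1,T)$ contains the primitive vector $(1,0)$ and projects onto $g\Delta^*$. So its shortest nonzero vector has norm at least $\delta(g\Delta^*)$, which tends to $1$. Thus $\delta(\Lambda(y_2,T))\to1$.

Finally, $c\cdot p=0$ and $c\cdot p'/T\to0$. So there is $c'=c+o(1)$ with $c'\cdot p=\sigma^{-1}T^{-3}$ and $c'\cdot p'=0$. Put $b'=y_2-\sigma c'$, which tends to $b$, and divide $x'$ by the greatest common divisor of its entries. For large $T$ all three assertions hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:01}(2)]
Let $\eta=1/400$. Choose numbers $\sigma_k$ with $|\sigma_k|\ge1$ which accumulate at every point of $\{|s|\ge1\}$. Start with $b=0$, $c=(1,0,0)$ and $x_1=(0,(0,1,0))$. At step $k$, apply Lemma \ref{lem:step} to the current pair $(b,c)$, to $x_k=(q_k,p_k)$ and to $\sigma_k$. It produces a time $T_k$, a new pair $(b,c)$, and a vector $x_{k+1}$ with $\norm{p_{k+1}}\le2T_k$. We may take $T_k$ increasing to infinity. For small $\epsilon$, the new pair satisfies $|c_2|,|c_3|<|c_1|$ and
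\begin{equation}\label{eq:open}
\delta(\Lambda(b+\sigma_kc,T_k))>1-1/k,\qquad|L_b(x_k)|<\eta T_k^{-3},\qquad|c\cdot p_k|<2T_k^{-3}.
\end{equation}
These are open conditions on $(b,c)$. So we can make the later changes so small that the pairs converge to a limit $(b,c)$, with $c\ne0$, which satisfies \eqref{eq:open} for every $k$. Put $\varphi(s)=b+sc$.

Let $|s|\le\eta$ and $4T_{k-1}\le T\le4T_k$. Then
\[
\norm{p_k}/T\le\tfrac12,\qquad T^3|L_{\varphi(s)}(x_k)|\le64(\eta+2\eta)<\tfrac12 .
\]
Hence $\Dir(\varphi(s))\le1/2$. On the other hand, the first inequality of \eqref{eq:open} gives $\Dir_\varphi(s)=1$ for all $|s|\ge1$. By Theorem \ref{thm:dir}, $\Dir(\varphi(s))=1$ for almost all such $s$.
\end{proof}

\end{document}
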